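\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{{\cal O}}
\newcommand{\res}{{\rm Res}\,}
\newcommand{\Spin}{{\rm Spin}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\Po}{{\sf P}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qed}{\hfill $\Box$ \medskip}

\begin{document}

\title{\bf The Siegel-Weil Formula on a Full Loop Group, Triality, and Multiplicity One}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Garland and Zhu \cite{GZ1,GZ2} extended the Siegel-Weil theorem to loop groups. In their formula the theta series is integrated over the power series points $G({\bf A}[[t]])$ of one member of the dual pair, that is, over half of its loop group. The later work on theta liftings \cite{LZ,CZ} also integrates over half of a loop group. In this paper we integrate over the arithmetic quotient of the whole loop group of $SL_2$. We prove a Siegel-Weil formula for the pair $(SL_2,O(4,4))$ and show that the integral is invariant under triality. We then use this to determine the theta correspondence for the loop pair $(SL_2,O(2,2))$. It follows that theta series span the automorphic forms on loop $SL_2$ at the critical level, and that these forms satisfy multiplicity one.

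We begin with the finite-dimensional models for these results. Let $W=\Z^2$ with the symplectic form $\det$, and let $V_k=\Z^k\oplus\Z^k$ with the form $((a,b),(a',b'))=a\cdot b'+b\cdot a'$. Then $SL_2$ and $O(V_k)$ are a dual pair acting on $W\otimes V_k$. For $k=4$ the integral of the theta series over $SL_2$ lies outside Weil's range of convergence \cite{W}. After regularization \cite{KR} it belongs to the minimal representation of $D_4$, which is invariant under triality \cite{K}. For $k=2$ we have $V_2=W\otimes W$, and the theta series is a function of three points of the upper half plane. Shimizu's theorem \cite{S} expresses its cuspidal part as a sum $\sum c_\varphi\,\varphi(x)\varphi(y)\varphi(z)$ over Hecke eigenforms.

We now pass to loop groups. Fix $0<q<1$, write $e(s)=e^{2\pi is}$, and for $u=\sum u_it^i\in\R((t))^n$ put
\begin{equation}\label{norm}
\|u\|^2=\sum_i q^{2i+1}|u_i|^2 .
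\end{equation}
Let $K$ be the group of elements of $SL_2(\R[t,t^{-1}])$ which are unitary on the circle $|t|=q$, and let
\[ X=SL_2(\R((t)))/K=SL_2(\R[[t]])/SO(2),\qquad \Gamma=SL_2(\Z((t))) . \]
An automorphic form of level $k$ is a continuous function on $X$ which transforms under $\Gamma$ by the $k$-th power of a certain positive cocycle (Definition \ref{form}). This is Garland's setting \cite{G}, with $q$ the loop rotation and the level recording the action of the center. The space $\Gamma\backslash X$ is compact, and the forms of level $4$ have an invariant integral (Proposition \ref{unfold}). Hence the forms of level $2$, the critical level, have an inner product. We denote their completion by $\cal H$.

Give $(W\otimes V_k)\otimes\R((t))$ the symplectic form $\la\,,\ra$ obtained by taking the residue at $t=0$. Let $w_-$ and $w_+$ be the polar and the regular part of a vector $w$, and put
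\[ \Phi_0(w)=e\big(-\tfrac12\la w_-,w_+\ra\big)\,e^{-\pi\|w_-\|^2}. \]
For $g\in SL_2(\R[[t]])$ and $h\in O(V_k)(\R[[t]])$ the theta series of \cite{Z,GZ2}, taken on the Gaussian vector, is
\begin{equation}\label{theta}
\Theta_k(g,h)=\sum_{w\in t^{-1}(W\otimes V_k)[t^{-1}]}\Phi_0\big((g\otimes h)^{-1}w\big).
\end{equation}
For $k=2,4$ and the elements $h$ considered below, it is an automorphic form of level $k$ in $x=gK$. So the case in which it can be integrated is $k=4$, and we define
\begin{equation}\label{I}
{\rm I}(h)=\int_{\Gamma\backslash X}\Theta_4(x,h)\,dx,\qquad h\in\Spin(V_4)(\R[[t]]).
\end{equation}
No regularization is needed.

To state the formula for ${\rm I}$, define elements of the orthogonal group by $m(A)(a,b)=(Aa,A^{-T}b)$ and $n(Y)(a,b)=(a,b+Ya)$, where $A$ is invertible and $Y$ is alternating. The values of ${\rm I}$ at the elements $n(Y)m(A)$ determine it (Lemma \ref{dense}). For a $2\times k$ matrix $u$ with columns $u_a$ put
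\[ \omega(u)=(\det(u_a,u_b))_{a,b},\qquad \la Y,\omega\ra=\sum_{a<b}Y_{ab}\omega_{ab}. \]
For a ring $R$ let $R_{[N]}=R[t]/(t^N)$. If $R$ is a field, let $C(R_{[N]})$ be the set of all $\omega(u)$ with $u\in M_{2\times4}(R_{[N]})$ and ${\rm rank}\,u(0)=2$. The local densities of $\omega=\omega(u)$ are
\begin{equation}\label{dens}
\delta_p(\omega)=\int_{SL_2(\Q_{p,[N]})}\Phi_p(gu)\,dg,\qquad
\delta_\infty^{j,A}(\omega)=\int_{SL_2(\R_{[N]})}\Phi^{j,A}_\infty(gu)\,dg .
\end{equation}
Here $\Phi_p$ is the characteristic function of the integral matrices, and $\Phi_\infty^{j,A}(u)$ is the probability density proportional to $\exp(-\pi q^j\|uA^{-T}\|^2)$. The measure $dg$ is the one induced on $\det=1$ by the standard measure on $2\times2$ matrices.

\begin{theorem}\label{SW}
Let $Y$ be alternating and $A$ invertible, of size $4$, with entries in $\R[[t]]$ and $\det A(0)>0$. Then
\begin{equation}\label{sw}
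{\rm I}(n(Y)m(A))=\sum_{j\in\Z}\frac{q^{j^2}}{\det A(0)^{j}}\lim_{N\to\infty}\sum_{\omega\in C(\Q_{[N]})}
e\big(\res t^j\la Y,\omega\ra\big)\,\delta_\infty^{j,A}(\omega)\prod_p\delta_p(\omega).
\end{equation}
The limits exist, and the sums converge absolutely.
\end{theorem}

As in Siegel's original formula, the right side is written with local densities. Their Fourier transforms are the values of the spherical section of level $2$ on the loop group of $\Spin(V_4)$ (Lemmas \ref{fourier} and \ref{spinor}). The Eisenstein series formed from that section diverges, and the right side of (\ref{sw}) takes its place.

For example, let $N=1$, $j=-1$ and $A=1$, and let $\omega$ be $d$ times a primitive integral vector. Then
\[ \delta^{j,A}_\infty(\omega)\prod_p\delta_p(\omega)=\frac6\pi\Big(\sum_{d'|d}d'\Big)\frac{e^{-2\pi|\omega|}}{|\omega|},\qquad |\omega|^2=\sum_{a<b}\omega_{ab}^2 . \]
This is visibly unchanged when $\omega$ is replaced by its Hodge dual. The same symmetry holds for every $N$, although the densities then depend on much more than $d$ and $|\omega|$. It gives our second theorem.

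\begin{theorem}\label{trial}
${\rm I}(\sigma h)={\rm I}(h)$ for all six diagram automorphisms $\sigma$ of $\Spin(V_4)$.
\end{theorem}

For $k=2$ we obtain from (\ref{theta}) a symmetric function $\theta(x,y,z)$ on $X^3$, of level $2$ in each variable. Its Fourier coefficients in $x$ are the kernels of Hecke operators $T(f,a)$ on $\cal H$, defined in (\ref{K}). The kernel of $T(f,a)$ is a Gaussian sum over the matrices in $M_2(\Z((t)))$ whose determinant has polar part $f$. The classical analogue is $T_n$ followed by a convolution at the infinite place.

\begin{theorem}\label{main}
{\rm (i)} Every automorphic form of level $2$ is a limit, uniformly on compact sets, of linear combinations of the theta series $z\mapsto\theta(x,y,z)$.

\noindent{\rm (ii)} There is an orthonormal basis $\{\varphi_i\}$ of $\cal H$, consisting of real automorphic forms and unique up to order and signs, such that in ${\cal H}^{\otimes3}$
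\begin{equation}\label{diag}
\theta(x,y,z)=\sum_i c_i\,\varphi_i(x)\varphi_i(y)\varphi_i(z),\qquad c_i\ne0\ \hbox{for all }i .
\end{equation}
{\rm (iii)} The operators $T(f,a)$ commute. Their joint eigenspaces are the lines spanned by the $\varphi_i$.
\end{theorem}

Thus the theta lifting for the loop pair $(SL_2,O(2,2))$ is injective on all of $\cal H$, and it sends $\varphi_i$ to $c_i\,\varphi_i\otimes\varphi_i$. Our results concern $SL_2$ over $\Q$ and the Gaussian vector. We do not treat symplectic groups of higher rank.

Several of the ideas have precedents. The symmetry in Theorem \ref{trial} was suggested by the S-duality of $SU(2)$ gauge theory with four flavors \cite{SW,Ga}, and the condition that the total level be $4$ is the anomaly condition of \cite{BL}. Hecke operators at the critical level appear for curves over local fields in \cite{EFK}, and commuting Hecke operators for nilpotent thickenings of curves appear in \cite{BKP}. A Tamagawa measure for loop groups over function fields is discussed in \cite{BK}. Gaussian measures on limits of Euclidean lattices are studied by Bost \cite{B}, and the change of model in Lemma \ref{poisson} is a form of the one in \cite{CZ}.

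In \S2 we construct the invariant integral, and in \S3 the Gaussian measures on $\Z((t))^n$. In \S4 we express the theta series through these measures. The symmetry of the local densities is proved in \S5, using the spinor representation of affine $D_4$. Theorems \ref{SW} and \ref{trial} are proved in \S6, Theorem \ref{main}(i) in \S7, and the rest of Theorem \ref{main} in \S8.

\section{The arithmetic quotient and its invariant integral}

Put $\cO=\Z((t))$. A {\it lattice} in $\Q((t))^n$ is the $\Q[[t]]$-span of a basis, and real lattices are defined in the same way. If $L\subset L'$ are real lattices, the vectors of $L'$ for which (\ref{norm}) is finite induce a Euclidean norm on $L'/L$. These norms are preserved by the group $K_n$ of elements of $GL_n(\R[t,t^{-1}])$ which are unitary on $|t|=q$. For $g\in GL_n(\R((t)))$ we put $\|u\|_g=\|g^{-1}u\|$, computed in $g^{-1}L'/g^{-1}L$. This depends only on the coset $gK_n$, which we call a {\it metric}.

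For a lattice $L$ in $\Q((t))^n$ let $L_\Z=L\cap\cO^n$. If $L\subset L'$, let $D_g(L',L)$ be the covolume of $L'_\Z/L_\Z$ in $(L'/L)\otimes\R$ for the metric $g$. It is multiplicative in towers, so it extends to all pairs of lattices with $D_g(L'',L')D_g(L',L)=D_g(L'',L)$. We have
\[ D_{\gamma g}(\gamma L',\gamma L)=D_g(L',L),\qquad \gamma\in GL_n(\cO). \]
Let $L_0=\Q[[t]]^n$ and $d(L)=\dim L_0/(L\cap L_0)-\dim L/(L\cap L_0)$.

Now let $n=2$. The group $K_2$ contains $O(2)$ and $\diag(1,t/q)$, so it is transitive on real lattices. Its intersection with $GL_2(\R[[t]])$ is $O(2)$. Thus the metrics form the space $GL_2(\R[[t]])/O(2)$, and $X$ consists of those with determinant in $K_1=\pm(t/q)^\Z$. We give $X$ the topology of coefficientwise convergence. The matrix
\[ \eta=\begin{pmatrix}0&-1\\ t&0\end{pmatrix} \]
normalizes $\Gamma$, and we let it act on $X$ through $q^{-1/2}\eta$. Let $U$ be the group of $u\in SL_2(\R[[t]])$ with $u(0)$ upper unitriangular. Every point of $X$ is uniquely $u\,\diag(y^{1/2},y^{-1/2})K$ with $u\in U$ and $y>0$. In these coordinates
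\begin{equation}\label{eta}
\eta(u,y)=(\eta u\eta^{-1},\,1/(qy)).
\end{equation}

Let $\cal T$ be the tree of homothety classes of lattices in $\Q((t))^2$. Let $\ell_0$ and $\ell_1$ be the classes of $L_0$ and $\eta L_0$. The stabilizer of $\ell_0$ in $\Gamma$ is $P=SL_2(\Z[[t]])$, that of $\ell_1$ is $P_1=\eta P\eta^{-1}$, and we put $B=P\cap P_1$. Since $SL_2(\Z)$ is transitive on ${\bf P}^1(\Q)$, the group $\Gamma$ is transitive on the edges of $\cal T$, and hence on the lattices with a given value of $d$. A vertex is called even or odd according to the parity of $d$.

For adjacent vertices $\ell,\ell'$, represented by $L\supset L'\supset tL$, and for $x\in X$, put
\[ y_x(\ell,\ell')=\frac{D_x(L,L')}{D_x(L',tL)},\qquad \Delta_x(\ell)=q^{d(L)^2/4}D_x(L,L_0). \]
Writing $L=\gamma\eta^dL_0$ with $\gamma\in\Gamma$, we find $D_x(L,tL)=q^{1+d(L)}$. It follows that $\Delta_x(\ell)$ depends only on $\ell$, and that
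\begin{equation}\label{yy}
y_x(\ell,\ell')\,y_x(\ell',\ell)=q^{-1},\qquad \frac{\Delta_x(\ell')^4}{\Delta_x(\ell)^4}=\frac{y_x(\ell',\ell)}{y_x(\ell,\ell')} .
\end{equation}
The Euclidean plane $L/tL$ determines a point of the upper half plane, and $y_x(\ell,\ell')$ is its height at the cusp $\ell'$. In particular $y_x(\ell_0,\ell_1)$ is the coordinate $y$. Three classical facts follow. The heights at two different neighbors of $\ell$ have product at most $1$. Some neighbor has height at least $\sqrt3/2$. Only finitely many neighbors have height at least a given $\epsilon>0$, as $x$ varies in a compact set.

\begin{defn}\label{form}
An automorphic form of level $k$ is a continuous function $\varphi$ on $X$ with $\varphi(\gamma^{-1}x)=\Delta_x(\gamma\ell_0)^k\varphi(x)$ for all $\gamma\in\Gamma$.
\end{defn}

Equivalently, the function $\varphi(x,\ell)=\Delta_x(\ell)^k\varphi(x)$ on $X\times\cal T$ is $\Gamma$-invariant. If $F$ is any invariant function on $X\times\cal T$, then
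\[ \Po_kF(x)=\sum_{\ell}F(x,\ell)\,\Delta_x(\ell)^{-k} \]
has the transformation law of level $k$. A function on $P\backslash X$ will be regarded as an invariant function on $X\times\cal T$ which vanishes at odd vertices.

The next lemma is a case of the reduction theory of \cite{G}. We include the short proof.

\begin{lemma}\label{red}
{\rm (a)} There is a compact set $\Omega\subset X$ which meets every $\Gamma$-orbit.

\noindent{\rm (b)} If $F\in C_c(P\backslash X)$, then only finitely many terms of $\Po_kF$ are non-zero on a given compact subset of $X$.
\end{lemma}

\pf Let $h_x(\ell)$ be the largest height at $\ell$. A subset of $P\backslash X$ is relatively compact if and only if $h_x(\ell_0)$ is bounded on it. Along a path without backtracking, let $y_i$ be the height of the $i$-th edge, seen from its initial vertex. By (\ref{yy}) and the first fact above, $y_{i+1}\le qy_i$.

(a) Start at $\ell_0$ and follow edges of height greater than $q^{-1/2}$ as long as possible. By (\ref{yy}) the path does not backtrack, so it stops, at a vertex with $h_x\le q^{-1/2}$. If this vertex is odd, cross one more edge, of height at least $\sqrt3/2$. In either case we reach an even vertex with $h_x\le2/q$.

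(b) Suppose a path of length $n\ge1$ from $\ell_0$ ends at a vertex with $h_x\le Y$. Then $y_{n-1}\ge1/(qY)$. Hence $y_i\ge1/(qY)$ for all $i$, and $q^{n-1}y_0\ge1/(qY)$. This bounds $n$ and leaves finitely many choices at each step. \qed

By the lemma we can fix $\kappa\in C_c(P\backslash X)$ with $\kappa\ge0$ and $\sum_\ell\kappa(x,\ell)=1$. The space $P\backslash SL_2(\R[[t]])$ is the inverse limit of the spaces $SL_2(\Z_{[N]})\backslash SL_2(\R_{[N]})$, so it has an invariant probability measure. Let $\mu$ be its image in $P\backslash X$, and let $\mu_1$ be the measure on $P_1\backslash X$ obtained from $\mu$ by $\eta$. For an invariant function $F$ on $X\times\cal T$ put
\[ {\bf m}(F)=\int_{P\backslash X}F(x,\ell_0)\,d\mu+\int_{P_1\backslash X}F(x,\ell_1)\,d\mu_1 . \]
For $\Psi$ of level $4$ we define $\int_{\Gamma\backslash X}\Psi\,dx={\bf m}(\kappa(x,\ell)\Psi(x,\ell))$.

\begin{prop}\label{unfold}
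If $F\ge0$ is invariant and measurable, then $\int_{\Gamma\backslash X}\Po_4F\,dx={\bf m}(F)$. In particular the integral does not depend on $\kappa$.
\end{prop}

\pf We show that for every invariant measurable $G(x,\ell,\ell')\ge0$,
\begin{equation}\label{transport}
{\bf m}\Big(\sum_{\ell'}G(x,\ell,\ell')\Big)={\bf m}\Big(\sum_{\ell}G(x,\ell,\ell')\frac{\Delta_x(\ell')^4}{\Delta_x(\ell)^4}\Big).
\end{equation}
The proposition is the case $G=F(x,\ell)\kappa(x,\ell')$. We may assume that $G$ is supported on pairs at a fixed distance $n$. The case $n=0$ is trivial.

Let $n=1$. By symmetry we may assume that $\ell$ is even. Both sides then unfold to $B\backslash X$. The measure $\mu$ lifts to $\frac3\pi\,y^{-1}du\,d^\times y$, where $du$ is the invariant probability measure on the quotient of $U$ by its integral points. By (\ref{eta}), $\mu_1$ lifts to $\frac3\pi\,y'^{-1}du\,d^\times y$ with $y'=1/(qy)$. By (\ref{yy}) the factor on the right of (\ref{transport}) is $y'/y$. So the two sides agree.

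For $n>1$ let $\ell''$ be the vertex preceding $\ell'$ on the path from $\ell$. Apply the case $n-1$ to the function of $(\ell,\ell'')$ obtained by summing $G$ over $\ell'$. Then apply the case $n=1$ to the function of $(\ell'',\ell')$ obtained by summing $G\,\Delta_x(\ell'')^4/\Delta_x(\ell)^4$ over $\ell$. \qed

\section{Gaussian measures}

Let $g\in GL_n(\R[[t]])$. For lattices $L,L'$ consider the measure on the countable set $\cO^n/L'_\Z$ which gives $u$ the mass
\begin{equation}\label{approx}
D_g(L,L')\,e^{-\pi\|u\|_g^2}.
\end{equation}
For $s>0$ put
\[ \vartheta_N(s)=\prod_{i\ge N}\ \sum_{\xi\in\Z^n}\exp(-\pi q^{-2i-1}|\xi|^2/s^2). \]
Estimating the factors one at a time gives $\log\vartheta_0(s)=O(\log^2(2+s))$, and $\vartheta_N(s)=1+O(\exp(-q^{-2N}/s^2))$ when $q^{-N}\ge s$.

\begin{lemma}\label{gauss}
As $L'$ shrinks to $0$, the images of the measures {\rm(\ref{approx})} in each fixed quotient of $\cO^n$ by a group $t^N\Z[[t]]^n$ converge in total variation. The limits define a finite measure $\nu_{g,L}$ on $\cO^n$. It depends only on $L$ and the metric, and
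\begin{equation}\label{equiv}
\nu_{g,L'}=D_g(L',L)\,\nu_{g,L},\qquad \gamma_*\nu_{g,L}=\nu_{\gamma g,\gamma L}\quad(\gamma\in GL_n(\cO)).
\end{equation}
Write $\nu_g=\nu_{g,L_0}$, and let $s$ be the operator norm of $g(0)^{-1}$. Then
\begin{equation}\label{cyl}
\nu_g(u+t^N\Z[[t]]^n)=(1+\epsilon)\,D_g(L_0,t^NL_0)\,e^{-\pi\|u\|_g^2},\qquad|\epsilon|\le\vartheta_N(s)-1,
\end{equation}
where the norm is taken modulo $t^NL_0$. The same estimate holds for the measures {\rm(\ref{approx})} with $L=L_0$ and $L'\subset t^NL_0$.
\end{lemma}

\pf By Poisson summation, a Gaussian sum over a coset of a Euclidean lattice is at most the sum over the lattice itself. So the Gaussian sum over a filtered lattice is at most the product of the sums over its graded pieces. For the filtration by powers of $t$, the $i$-th piece is $\Z^n$ with the norm $q^{i+1/2}|g(0)^{-1}\cdot|$. This shows that (\ref{approx}) has finite total mass.

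Let $L=L_0$ and $L'\subset t^NL_0$. Sum (\ref{approx}) over a class $u$ modulo $t^N$ and apply Poisson summation. The result is $D_g(L_0,t^NL_0)e^{-\pi\|u\|_g^2}$ times a sum
\[ \sum_\xi e^{-\pi\|\xi\|^2}\chi_u(\xi) \]
over the lattice dual to $(t^NL_0)_\Z/L'_\Z$, where $\chi_u$ is a unitary character. As $L'$ shrinks, these dual lattices increase, and their norms and characters are compatible. The Gaussian sum over their union is at most $\vartheta_N(s)$, by the filtration bound. This gives the convergence and (\ref{cyl}). The limits are compatible as $N$ varies, so Kolmogorov's theorem gives $\nu_{g,L}$. The identities (\ref{equiv}) hold for the measures (\ref{approx}), and hence in the limit. \qed

\begin{lemma}\label{null}
Let $k\ge2$ and identify $\cO^{2k}$ with $M_{2\times k}(\cO)$. The matrices of rank less than $2$ form a null set for $\nu_g$.
\end{lemma}

\pf By (\ref{cyl}), the conditional law of the coefficient $u_N$, given the earlier ones, is for large $N$ at most twice a shifted discrete Gaussian of width comparable to $q^{-N}$. So every affine hyperplane has conditional probability $O(q^N)$. Let $u'$ consist of the first two columns. The event $u'=0$ is therefore null. If $u'$ has leading term $u'_mt^m$ and $N>m$, then the coefficient of $t^{m+N}$ in $\det u'$ is a non-constant affine function of $u'_N$, once the earlier coefficients are fixed. So the event $\det u'=0$ is null. \qed

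For $g\in GL_2(\R((t)))$ and $A\in GL_k(\R[[t]])$, the metric $g\otimes A$ on $2\times k$ matrices is $\|g^{-1}uA^{-T}\|$. It depends on $g$ only through $gK_2$. For a lattice $L$ in $\Q((t))^2$ let $L^k$ be the lattice of matrices with columns in $L$. The determinant of $A$ on $(L'/L)^k$ is $\det A(0)^{\dim L'/L}$. Hence
\begin{equation}\label{tensor}
\nu_{x\otimes A,\,L^k}=D_x(L,L_0)^k\,|\det A(0)|^{d(L)}\,\nu_{x\otimes A}.
\end{equation}

\section{Theta series}

By the filtration bound, the series (\ref{theta}) converges absolutely and locally uniformly. It is invariant on the right under $SO(2)$ and under the constant $h$ which preserve the Euclidean norm.

\begin{lemma}\label{integral}
$\Theta_k$ is invariant on the left under $SL_2(\Z[[t]])\times O(V_k)(\Z[[t]])$.
\end{lemma}

\pf If $z$ is regular, then $\Phi_0(w+z)=\Phi_0(w)e(-\frac12\la w,z\ra)$. Let $\gamma$ belong to the integral group. The map $w\mapsto(\gamma w)_-$ permutes the integral polar vectors. So it suffices to show that $\la(\gamma w)_-,(\gamma w)_+\ra$ is even for such $w$. Define
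\[ Q(e_1\otimes v+e_2\otimes v')=\res(v,v')\bmod2 . \]
Since $V_k$ is even, $Q$ is invariant under $\gamma$. Its polarization is $\la\,,\ra$ modulo $2$, and it vanishes on polar vectors and on regular vectors. Therefore $\la(\gamma w)_-,(\gamma w)_+\ra\equiv Q(\gamma w)=Q(w)=0$. \qed

\begin{lemma}\label{poisson}
For $Y$ alternating and $A$ invertible, with entries in $\R[[t]]$,
\begin{equation}\label{model}
\Theta_k(g,n(Y)m(A))=\int_{M_{2\times k}(\cO)}e\big(\res\la Y,\omega(u)\ra\big)\,d\nu_{g\otimes A}(u).
\end{equation}
\end{lemma}

\pf Write $W\otimes V_k=E\oplus E^*$ with $E=M_{2\times k}(\Z)$, and let $R=g\otimes A$ act on $E\otimes\R((t))$. The inverse of $g\otimes n(Y)m(A)$ sends $(u,\xi)$ to
\[ (u',\xi')=(R^{-1}u,\ R^T(\xi-Su)), \]
where $S$ is symmetric and $(Su)(u)=2\la Y,\omega(u)\ra$. If $u$ and $\xi$ are polar, then $\res\xi'(u')=-\res(Su)(u)$. Hence the corresponding term of (\ref{theta}) is
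\begin{equation}\label{term}
e\big(\tfrac12\res(Su)(u)+\res\xi'_-(u'_+)\big)\exp\big(-\pi\|u'_-\|^2-\pi\|\xi'_-\|^2\big).
\end{equation}
Fix the polar vector $u$, and let $N$ exceed the order of its pole. The part of the right side of (\ref{model}) with polar part $u$ is the limit of
\[ D_R(L_0,t^NL_0)\sum_{z\in E[[t]]/t^N}e\big(\tfrac12\res(Su)(u)+\res(Su)(z)\big)\exp\big(-\pi\|u'_-\|^2-\pi\|u'_++R^{-1}z\|^2\big). \]
Apply Poisson summation in $z$, with the substitution $z'=u'_++R^{-1}z$. The weights $q^{2i+1}$ and $q^{-2i-1}$ of dual coefficients are inverse to each other. So we obtain the sum of (\ref{term}) over the $\xi$ with a pole of order at most $N$. Let $N\to\infty$ and sum over $u$. \qed

\begin{lemma}\label{dense}
Let $G$ be a simple, simply connected Chevalley group and $Q$ a proper parabolic subgroup. Then $G(\Z[[t]])\,Q(\R[[t]])$ is dense in $G(\R[[t]])$.
\end{lemma}

\pf Let ${\cal F}=G/Q$, and let $Z$ be the closure in ${\cal F}(\R_{[N]})$ of the $G(\Z_{[N]})$-orbit of the base point. We must show that $Z$ is the whole space. The group $G(\Z)$ is transitive on ${\cal F}(\Q)$, which is dense in ${\cal F}(\R)$. So $Z$ contains all constant jets.

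For $p\in{\cal F}(\R)$ let $\mathfrak q_p$ be the Lie algebra of the stabilizer. Outside a countable union of proper subvarieties, no non-zero rational linear form on $\mathfrak g$ vanishes on $\mathfrak q_p$. For such $p$ the image of $\mathfrak g(\Z)$ in $\mathfrak g(\R)/\mathfrak q_p$ is dense, by Kronecker's theorem. The integral elements congruent to $1$ modulo $t^i$ translate the $i$-th coefficient of a jet at $p$ by this image. By induction on $N$, $Z$ contains all jets at $p$. These jets are dense. \qed

For $k=2$ identify $V_2$ with $W\otimes W$, and put
\[ \theta(x,y,z)=\Theta_2(g_1,g_2\otimes g_3),\qquad x=g_1K,\ y=g_2K,\ z=g_3K. \]
Permutations of the factors of $W\otimes W\otimes W$ preserve the lattice, the norm and the symplectic form. So $\theta$ is symmetric. Conjugation by $\diag(1,-1)$ defines an involution $x\mapsto\bar x$ of $X$. This matrix changes the sign of the symplectic form, so
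\begin{equation}\label{conj}
\theta(\bar x,y,z)=\overline{\theta(x,y,z)}.
\end{equation}
For $b\in\R[[t]]$ and $a\in\R[[t]]$ with $a(0)>0$, put
\[ x(b,a)=\begin{pmatrix}1&0\\ b&1\end{pmatrix}\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix}K,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}. \]
By Lemma \ref{dense} the $P$-translates of these points are dense in $X$. If $y=hK$, the pair $(x(b,a),y)$ acts on $V_2$ as $n(bJ)m(ah)$. So (\ref{model}) gives
\begin{equation}\label{fourierexp}
\theta(x(b,a),y,z)=\sum_{f\in t^{-1}\Z[t^{-1}]}e(\res bf)\,K_{f,a}(y,z),
\end{equation}
where
\begin{equation}\label{K}
K_{f,a}(y,z)=\nu_{z\otimes ah}\big(\{u\in M_2(\cO):\det u\equiv f\bmod\Z[[t]]\}\big).
\end{equation}
We let $T(f,a)$ be the operator on $\cal H$ with kernel $K_{f,a}$. This is meaningful by the following proposition.

\begin{prop}\label{auto}
The function $\theta$ is automorphic of level $2$ in each variable. For $h\in\Spin(V_4)(\R[[t]])$, the function $\Theta_4(\cdot,h)$ is automorphic of level $4$.
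\end{prop}

\pf We have $\omega(\gamma u)=\omega(u)$ for $\gamma\in\Gamma$. By (\ref{equiv}) and (\ref{tensor}), the right side of (\ref{model}) therefore has level $k$. The general case follows from Lemmas \ref{integral} and \ref{dense} by continuity, and from the symmetry of $\theta$. \qed

\section{Local densities}

Let $*$ be the Hodge star on alternating $4\times4$ matrices. For $A\in GL_4(\R[[t]])$ with $\det A(0)>0$ put $A^*=(\det A)^{1/2}A^{-T}$. Then
\begin{equation}\label{star}
\la*Y,*\omega\ra=\la Y,\omega\ra,\qquad *(A\omega A^T)=A^*(*\omega)A^{*T},\qquad\det A^*=\det A .
\end{equation}

Let $Q\subset\Spin(V_4)$ be the stabilizer of $0\oplus\Z^4$. We use the Chevalley basis formed from the standard basis of $V_4$, and a Borel subgroup contained in $Q$. The diagram automorphisms are defined over $\Z$ and permute the root vectors up to sign. Let $\sigma$ be the transposition fixing the node which defines $Q$. On the Levi subgroup it fixes the connected center and induces the outer automorphism of $SL_4$. Hence there is a signed permutation matrix $w$ such that, on the identity component of $Q(\R[[t]])$,
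\begin{equation}\label{sigma}
\sigma(m(A))=m(wA^*w^{-1}),\qquad\sigma(n(Y))=n(\pm w(*Y)w^{-1}).
\end{equation}
The second formula follows from the first by Schur's lemma.

Let $v$ be a place of $\Q$ and $\psi_v$ its standard additive character. Put $\Phi_\infty=\Phi_\infty^{0,1}$. For $Y=\sum_{m=1}^NY_mt^{-m}$, with $Y_m$ alternating over $\Q_v$, let $H_Y$ be the block Hankel matrix
\[ H_Y=(Y_{i+i'+1})_{0\le i,i'<N}, \]
where $Y_m=0$ for $m>N$. If $v=\infty$ we first replace $Y_m$ by $q^{-m}Y_m$. The matrix $H_Y$ is alternating, so it defines an element of $\bigwedge^2\Q_v^{4N}$. The coordinates of its exponential $\exp H_Y\in\bigwedge\Q_v^{4N}$ are the principal Pfaffians of $H_Y$. We give the exterior algebra the maximum norm if $v$ is finite, and the Euclidean norm if $v=\infty$.

\begin{lemma}\label{fourier}
$\displaystyle\int_{M_{2\times4}(\Q_{v,[N]})}\Phi_v(u)\,\psi_v\big(\res\la Y,\omega(u)\ra\big)\,du=\|\exp H_Y\|_v^{-2}$.
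\end{lemma}

\pf The function $\res\la Y,\omega(u)\ra$ is the bilinear form $H_Y$ evaluated on the two rows of $u$. For $v=\infty$ this holds after the coefficients of $u$ are rescaled to have the standard Gaussian law. Both sides are unchanged when $H_Y$ is transformed by $GL_{4N}(\Z_p)$, respectively $O(4N)$. So we may assume that $H_Y$ is a direct sum of blocks $\lambda J$. Both sides are multiplicative in the blocks. For one block both equal $\max(1,|\lambda|_p)^{-2}$, respectively $(1+\lambda^2)^{-1}$. \qed

\begin{lemma}\label{spinor}
$\|\exp H_{*Y}\|_v=\|\exp H_Y\|_v$ for every place $v$.
\end{lemma}

\pf We use the spinor construction of the basic module \cite{F,KP}. The Clifford algebra of $V_4\otimes\Q[t,t^{-1}]$, with the residue form, acts on the exterior algebra of $V_4\otimes t^{-1}\Q[t^{-1}]$. The affine algebra of type $D_4^{(1)}$ acts by
\[ (a\wedge b)\,t^m\mapsto\sum_{i+i'=m-1}:(at^i)(bt^{i'}):\ . \]
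The even part $\cal V$ of the exterior algebra is the irreducible module of highest weight $\Lambda_0$, with highest weight vector $1$. The monomials in the standard basis are orthonormal for its contravariant form.

Regard $Y$ as an element of the loop algebra of the nilradical of $Q$. It acts on the subalgebra generated by $(0\oplus\Q^4)\otimes t^{-1}\Q[t^{-1}]$ as exterior multiplication by $\pm H_Y$. For $v=\infty$ we use the rescaled $Y$; the rescaling commutes with $*$. Thus
\[ \|\exp H_Y\|_v=\|\exp(Y)\cdot1\|_v . \]
This number is unchanged by $Y\mapsto-Y$ and by $Y\mapsto wYw^{-1}$. By (\ref{sigma}) it suffices to prove that it is unchanged by $\sigma$.

The automorphism $\sigma$ extends to the affine algebra, preserving the triangular decomposition and $\Lambda_0$. So there is an isometry $\tilde\sigma$ of $\cal V$ which fixes $1$ and satisfies $\tilde\sigma\xi\tilde\sigma^{-1}=\sigma(\xi)$ for all $\xi$ in the affine algebra. This proves the lemma for $v=\infty$.

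Let $v=p$. A real root vector $\xi_\alpha$ acts as a locally finite sum of commuting integral operators of square zero. So the $\Z_p$-lattice $\cal M$ spanned by the monomials is stable under the group $K_p$ generated by all $\exp(s\xi_\alpha)$ with $s\in\Z_p$. The same holds for $\tilde\sigma^{-1}\cal M$, and $1$ is a primitive vector of both lattices. The operator $\exp(Y)$ is a finite product of operators $\exp(s\xi_\alpha)$ with $s\in\Q_p$. By the Iwasawa decomposition,
\[ \exp(Y)\cdot1=c\,k\cdot1,\qquad c\in\Q_p^\times,\ k\in K_p . \]
(This follows from the Bruhat decomposition by induction on length, because $SL_2(\Z_p)$ is transitive on ${\bf P}^1(\Q_p)$; compare \cite{G}.) Hence the norms defined by $\cal M$ and by $\tilde\sigma^{-1}\cal M$ both take the value $|c|_p$ on this vector. The second of them is $\|\exp(\sigma Y)\cdot1\|_p$. \qed

\begin{prop}\label{local}
$\delta_p(*\omega)=\delta_p(\omega)$ and $\delta_\infty^{j,A^*}(*\omega)=\delta_\infty^{j,A}(\omega)$. Moreover all these densities are even functions of $\omega$.
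\end{prop}

\pf The matrices with ${\rm rank}\,u(0)=2$ have full measure. They form a principal $SL_2(\Q_{v,[N]})$-bundle over $C(\Q_{v,[N]})$. Let $d\omega$ be the quotient of $du$ by $dg$. It is invariant under $SL_4(\Q_{v,[N]})$, which acts transitively on the base. The involution $*$ preserves the base and normalizes this action, so it preserves $d\omega$.

The image of $\Phi_v\,du$ under $\omega$ is $\delta_v\,d\omega$, where $\delta_\infty=\delta_\infty^{0,1}$, and $\delta_v$ is continuous. By Lemmas \ref{fourier} and \ref{spinor} the Fourier transform of this measure is invariant under $*$. Hence $\delta_v(*\omega)=\delta_v(\omega)$. Interchanging the rows of $u$ shows that $\delta_v$ is even. Finally
\[ \delta_\infty^{j,A}(\omega)=q^{4jN}\det A(0)^{-2N}\,\delta_\infty(q^jA^{-1}\omega A^{-T}), \]
and we apply (\ref{star}). \qed

\section{Siegel-Weil formula and triality}

\noindent{\it Proof of Theorem \ref{SW}.} For a lattice $L$ in $\Q((t))^2$, let $S_L$ be the set of $u\in M_{2\times4}(\cO)$ whose columns generate $L$ over $\Q[[t]]$. By Lemma \ref{null} these sets partition $M_{2\times4}(\cO)$ up to a null set. By (\ref{model}) and (\ref{tensor}), $\Theta_4(\cdot,n(Y)m(A))=\Po_4F$, where
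\[ F(x,\ell)=\sum_{L\in\ell}\frac{q^{d(L)^2}}{\det A(0)^{d(L)}}\int_{S_L}e\big(\res\la Y,\omega(u)\ra\big)\,d\nu_{x\otimes A,\,L^4}(u). \]
This function is invariant by (\ref{equiv}). Everything is dominated by the case $Y=0$, where the terms are non-negative and $\Po_4F$ is continuous. So Proposition \ref{unfold} applies, with absolute convergence.

The lattices in $\ell_0$ and $\ell_1$ are the $\eta^jL_0$, $j\in\Z$, and $d(\eta^jL_0)=j$. In the $j$-th term replace $u$ by $\eta^ju$ and $x$ by $\eta^jx$. Since $\det\eta=t$, we obtain
\[ {\rm I}(n(Y)m(A))=\sum_j\frac{q^{j^2}}{\det A(0)^{j}}\ {\rm I}_j, \]
where
\[ {\rm I}_j=\int_{P\backslash X}\int_{S_{L_0}}e\big(\res t^j\la Y,\omega(u)\ra\big)\,d\nu_{x\otimes q^{-j/2}A}(u)\,d\mu(x). \]
Here $S_{L_0}$ consists of the $u\in M_{2\times4}(\Z[[t]])$ with ${\rm rank}\,u(0)=2$. The inner integrand depends only on $u$ modulo $t^{|j|+1}$. By Lemma \ref{gauss}, the inner integral at $x=gK$ is the limit as $N\to\infty$ of
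\begin{equation}\label{levelN}
\sum_{u\in M_{2\times4}(\Z_{[N]}),\ {\rm rank}\,u(0)=2}e\big(\res t^j\la Y,\omega(u)\ra\big)\,\Phi_\infty^{j,A}(g^{-1}u).
\end{equation}

These sums are bounded uniformly in $N$ and $x$. Indeed, take $g(0)$ in the standard fundamental domain, with height $y$. Since $u(0)$ has rank $2$, its second row is non-zero. So the Gaussian sum over $u(0)$ is $O(y^2e^{-cy})$ for some $c>0$. By (\ref{cyl}) with $N=1$, the remaining coefficients contribute at most $\exp(O(\log^2(2+y)))$. Hence ${\rm I}_j$ is the limit of the integrals of (\ref{levelN}).

For the measure $dg$ of (\ref{dens}), $SL_2(\Z_{[N]})\backslash SL_2(\R_{[N]})$ has volume $\zeta(2)$, and $SL_2(\Z_{p,[N]})$ has volume $1-p^{-2}$. The group $SL_2(\Z_{[N]})$ acts freely on the matrices in (\ref{levelN}). Let $r(\omega)$ be the number of its orbits with $\omega(u)=\omega$. Unfolding, the integral of (\ref{levelN}) is
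\[ \zeta(2)^{-1}\sum_{\omega\in C(\Q_{[N]})}r(\omega)\,e\big(\res t^j\la Y,\omega\ra\big)\,\delta_\infty^{j,A}(\omega). \]
The rational solutions of $\omega(u)=\omega$ form one orbit of $SL_2(\Q_{[N]})$. By strong approximation, $r(\omega)$ is the product of the corresponding numbers of orbits over the rings $\Z_{p,[N]}$. These numbers are $\delta_p(\omega)/(1-p^{-2})$. Thus $r(\omega)/\zeta(2)=\prod_p\delta_p(\omega)$, which proves (\ref{sw}). \qed

In (\ref{sw}) substitute $\omega\mapsto\pm*\omega$. By (\ref{star}) and Proposition \ref{local},
\begin{equation}\label{dual}
{\rm I}(n(Y)m(A))={\rm I}(n(\pm*Y)\,m(A^*)).
\end{equation}

\noindent{\it Proof of Theorem \ref{trial}.} The function ${\rm I}$ is continuous and is invariant on the left under $\Spin(V_4)(\Z[[t]])$. It is also invariant under conjugation by the signed permutation matrices in $O(V_4)(\Z)$. The transposition of the two half-spin nodes is such a conjugation. For the transposition $\sigma$ of \S5, formulas (\ref{sigma}) and (\ref{dual}) show that ${\rm I}\circ\sigma={\rm I}$ on the identity component of $Q(\R[[t]])$. Every component of this group meets $Q(\Z)$. So Lemma \ref{dense} gives ${\rm I}\circ\sigma={\rm I}$ everywhere. These two transpositions generate the group of diagram automorphisms. \qed

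\begin{cor}\label{cross}
The function
\[ {\rm I}(x_1,y_1,x_2,y_2)=\int_{\Gamma\backslash X}\theta(x_1,y_1,z)\,\theta(x_2,y_2,z)\,dz \]
is symmetric in its four arguments.
\end{cor}

\pf Since $V_4=V_2\oplus V_2$, this is a value of (\ref{I}). It suffices to prove that $x_1$ and $x_2$ can be interchanged. By Lemma \ref{dense} we may take $x_i=x(b_i,a_i)$. Let $y_i=h_iK$. The corresponding element of the orthogonal group is $n(Y)m(A)$ with
\[ Y=\diag(b_1J,b_2J),\qquad A=\diag(a_1h_1,a_2h_2). \]
Then $*Y=\diag(b_2J,b_1J)$ and $A^*=\diag(a_2h_1^{-T},a_1h_2^{-T})$. Now $h_i^{-T}=Jh_iJ^{-1}$ represents the point $Jy_i$, and $J\in P$. So the assertion follows from (\ref{dual}). \qed

\section{The basis problem}

We prove Theorem \ref{main}(i) by constructing an approximate identity from the kernels (\ref{K}).

Let $\cal S$ be the closed span of the functions $\theta(x,y,\cdot)$, for uniform convergence on the compact set $\Omega$ of Lemma \ref{red}. By (\ref{fourierexp}) it contains every $K_{f,a}(y,\cdot)$. Any form $\varphi$ of level $2$ equals $\Po_2(\kappa\varphi)$. The function $\kappa\varphi$ is the uniform limit of its averages over congruence subgroups, and these have support in a fixed compact set. By Lemma \ref{red}(b), it therefore suffices to show that $\Po_2F\in\cal S$ when $F\in C_c(P\backslash X)$ depends only on $g$ modulo $t^M$, for some even $M\geq 2$.

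Let $z=gK$, $y=hK$ and $\tau\ge2$. Let $\nu^\tau_{z,y}$ be the Gaussian measure on $M_2(\cO)$ for the standard lattice and the norm $\tau^{1/2}\|g^{-1}uh\|$. Put
\[ {\cal U}=\{u\in M_2(\cO):\det u\in1+t^M\Z[[t]]\},\qquad{\cal U}_0={\cal U}\cap M_2(\Z[[t]]). \]
The substitution $u\mapsto t^{M/2}uJ$ shows that $\nu^\tau_{z,y}({\cal U})$ is a constant multiple of $K_{f,a}(y,z)$, with $f=t^{-M}$ and $a=q^{-M/2}\tau^{-1/2}$. Hence
\[ \Psi_\tau(z)=\int_{P\backslash X}\nu^\tau_{z,y}({\cal U})\,F(y)\,d\mu(y) \]
belongs to $\cal S$. For $u\in\cal U$ the lattice $uL_0$ has $d=0$. Partitioning $\cal U$ according to this lattice, and using (\ref{equiv}) and (\ref{tensor}), we get
\begin{equation}\label{psi}
\Psi_\tau=\Po_2F_\tau,\qquad F_\tau(z)=\int_{P\backslash X}\nu^\tau_{z,y}({\cal U}_0)\,F(y)\,d\mu(y).
\end{equation}

\begin{lemma}\label{far}
There is a finite set $\Lambda$ of even vertices, independent of $\tau$, such that the terms of $\Po_2F_\tau$ outside $\Lambda$ contribute at most $\exp(-\pi\tau(2q+1)+O(\log^2\tau))$ on $\Omega$.
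\end{lemma}

\pf For $z\in\Omega$ and $y$ in the support of $F$, choose $g$ and $h$ in fixed compact sets. If $u$ has a pole of order $m$, its leading coefficient contributes at least a fixed multiple of $q^{-2m}$ to $\|g^{-1}uh\|^2$. So there is an $m_0\ge1$ with the following property. If $\|g^{-1}uh\|^2<2q+1$, the norm being taken modulo $t^{m_0}$, then the pole of $u$ has order less than $m_0$. Such $u$ lie in a finite set of classes modulo $t^{m_0}$, independent of $z$ and $y$.

If $u\in\cal U$ has a pole of order less than $m_0$, so does $u^{-1}$. Hence $uL_0$ depends only on $u$ modulo $t^{m_0}$. Let $\Lambda$ be the finite set of vertices which arise from our classes. By (\ref{cyl}), the other classes have total measure at most
\[ \exp(O(\log^2\tau))\ e^{-\pi(\tau-1)(2q+1)}\sum_{u\bmod t^{m_0}}e^{-\pi\|g^{-1}uh\|^2}, \]
and the last sum is bounded. \qed

\begin{lemma}\label{near}
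Given a compact set $\Omega'\subset X$, there are numbers
\[ m_\tau\ge\exp(-2\pi q\tau-O(\log^2\tau)) \]
such that $F_\tau/m_\tau\to F$ uniformly on $\Omega'$ as $\tau\to\infty$.
\end{lemma}

\pf Choose $N\ge M$ with $N=O(\log\tau)$ so that the error $\epsilon$ in (\ref{cyl}) is $O(1/\tau)$ for $z\in\Omega'$ and $y$ in the support of $F$. The covolume in (\ref{cyl}) is $D=\tau^{2N}q^{2N^2}$, and $|\log D|=O(\log^2\tau)$.

Modulo $t^N$, an element of ${\cal U}_0$ is uniquely $\diag(f,1)\gamma$, with $f\in1+t^M\Z_{[N]}$ and $\gamma\in SL_2(\Z_{[N]})$. Unfold the integral in (\ref{psi}) and put $w=g^{-1}\diag(f,1)h$. Then $h\equiv gw$ modulo $t^M$, and we obtain
\[ F_\tau(gK)=\int F(gw)\,d\beta_\tau(w)+O(m_\tau/\tau). \]
Here $\beta_\tau$ is the measure $\zeta(2)^{-1}De^{-\pi\tau\|w\|^2}dw$ on the union of the sets
\[ \{w\in M_2(\R_{[N]}):\det w=f\}, \]
$dw$ is the measure induced on each of them, and $m_\tau$ is the total mass of $\beta_\tau$. The measure $\beta_\tau$ does not depend on $g$.

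For the lower bound take $f=1$, and let the coefficients of $w_{11}-1$, $w_{12}$ and $w_{21}$ be at most $1/(\tau N)$ in absolute value. On this set $\|w\|^2\le2q+O(1/\tau)$, and its measure for $dw$ is at least $\exp(-O(\log^2\tau))$. This gives the bound for $m_\tau$.

Next we claim that $\sum_f\int e^{-\pi\|w\|^2}dw\le\exp(O(N^2))$. Write $w=\sum w_it^i$. For $i\geq 1$, the coefficient of $t^i$ in $\det w$ is an affine function of $w_i$, once the earlier coefficients are fixed, and its gradient has length $|w_0|\ge1$. So the sum over its integer values of the integrals over $w_i$ is $O(q^{-4i})$. The integral over $w_0\in SL_2(\R)$ converges, and the claim follows. Hence for fixed $\epsilon_1>0$,
\[ \beta_\tau(\|w\|^2\ge2q+\epsilon_1)\le\exp(-\pi\tau(2q+\epsilon_1)+O(\log^2\tau))=o(m_\tau). \]
Finally $|w_0|^2\ge2$, with equality only on $SO(2)$. So if $\|w\|^2<2q+\epsilon_1$, then $w$ modulo $t^M$ is within $O(\epsilon_1^{1/2})$ of $SO(2)$. Since $F$ is continuous and invariant under $SO(2)$, the lemma follows. \qed

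Enlarge $\Lambda$ to contain all the vertices which contribute to $\Po_2F$ on $\Omega$. Apply Lemma \ref{near} to the union of the sets $\gamma^{-1}\Omega$, taking one $\gamma$ for each vertex $\gamma\ell_0\in\Lambda$. By Lemma \ref{far} the vertices outside $\Lambda$ contribute $o(m_\tau)$ to $\Psi_\tau$. Therefore $\Psi_\tau/m_\tau\to\Po_2F$ uniformly on $\Omega$. This proves Theorem \ref{main}(i).

\section{Corollaries: the theta correspondence and multiplicity one}

For $x\in X$ define an operator on $\cal H$ by
\[ A_x\varphi(y)=\int_{\Gamma\backslash X}\theta(x,y,z)\varphi(z)\,dz . \]
Its kernel is continuous on a compact space. So $A_x$ is compact, and its image consists of continuous forms.

\medskip
\noindent{\it Proof of Theorem \ref{main}{\rm(ii)}.} The kernel of $A_{x_1}A_{x_2}$ is ${\rm I}(x_1,y_1,x_2,y_2)$. By Corollary \ref{cross} the operators $A_x$ commute. By (\ref{conj}), the operators
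\[ \tfrac12(A_x+A_{\bar x}),\qquad\tfrac1{2i}(A_x-A_{\bar x}) \]
have real symmetric kernels. They form a commuting family of compact self-adjoint operators. If $A_x\varphi=0$ for all $x$, then $\bar\varphi$ is orthogonal to every $\theta(x,y,\cdot)$, and so $\varphi=0$ by Theorem \ref{main}(i). Hence $\cal H$ is the orthogonal sum of joint eigenspaces. Each of them is spanned by real continuous forms, and on each the eigenvalue $\chi(x)$ of $A_x$ is a non-zero function of $x$.

Let $\varphi\neq 0$ belong to such an eigenspace. Then
\[ \chi(x)\varphi(y)=\int_{\Gamma\backslash X}\theta(x,y,z)\varphi(z)\,dz . \]
The right side is symmetric in $x$ and $y$, so $\varphi$ is a multiple of $\chi$. Thus every joint eigenspace is a line. Choose a real unit vector $\varphi_i$ in each line. Then
\begin{equation}\label{eigen}
A_x\varphi_i=c_i\varphi_i(x)\,\varphi_i,\qquad c_i\ne0,
\end{equation}
which is equivalent to (\ref{diag}). Any basis satisfying (\ref{diag}) consists of joint eigenvectors of the $A_x$, and this gives the uniqueness. \qed

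\noindent{\it Proof of Theorem \ref{main}{\rm(iii)}.} By (\ref{fourierexp}) and (\ref{eigen}), $T(f,a)\varphi_i=\lambda_i(f,a)\varphi_i$, where
\begin{equation}\label{hecke}
\lambda_i(f,a)=c_i\int_{\R[[t]]/\Z[[t]]}\varphi_i(x(b,a))\,e(-\res bf)\,db .
\end{equation}
So the $T(f,a)$ commute. Suppose that $\lambda_i=\lambda_{i'}$. A continuous function on the compact group $\R[[t]]/\Z[[t]]$ is determined by its Fourier coefficients. Hence $c_i\varphi_i$ and $c_{i'}\varphi_{i'}$ agree at all points $x(b,a)$. By Lemma \ref{dense} they agree on $X$, and so $i=i'$. \qed

Formula (\ref{hecke}) is the loop analogue of Hecke's relation between the eigenvalues and the Fourier coefficients of a modular form. Applying Parseval's identity to (\ref{eigen}), we also obtain the spectral expansion of the Siegel-Weil integral.

\begin{cor}
For all $x_1,\dots,x_4\in X$,
\[ {\rm I}(x_1,x_2,x_3,x_4)=\sum_ic_i^2\,\varphi_i(x_1)\varphi_i(x_2)\varphi_i(x_3)\varphi_i(x_4), \]
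and the series converges absolutely.
\end{cor}

\end{document}
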